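\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{mthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newenvironment{pf}{\noindent{\em Proof.}}{\hfill$\Box$\medskip}

\def\A{\mathbb A}\def\C{\mathbb C}\def\bD{\mathbb D}\def\E{\mathbb E}
\def\bP{\mathbb P}\def\Q{\mathbb Q}\def\Z{\mathbb Z}
\def\cB{\mathcal B}\def\cD{\mathcal D}\def\cE{\mathcal E}\def\cG{\mathcal G}
\def\cL{\mathcal L}\def\cM{\mathcal M}\def\cN{\mathcal N}\def\cO{\mathcal O}
\def\cP{\mathcal P}\def\cT{\mathcal T}\def\cU{\mathcal U}\def\cY{\mathcal Y}
\def\fC{\mathfrak C}\def\fI{\mathfrak I}\def\fM{\mathfrak M}\def\fQ{\mathfrak Q}
\def\fS{\mathfrak S}\def\fT{\mathfrak T}\def\fU{\mathfrak U}\def\fV{\mathfrak V}
\def\fW{\mathfrak W}
\def\be{\beta}\def\oM{\overline M}\def\lra{\longrightarrow}
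\DeclareMathOperator{\ev}{ev}\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Ell}{Ell}\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Elliptic Curve Counts in Calabi-Yau $n$-Folds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a genus 1 Gopakumar-Vafa formula for projective Calabi-Yau $n$-folds, for all $n\ge4$ and with no genericity hypothesis. The genus 1 Gromov-Witten invariants split into two parts. The first comes from \'etale covers of elliptic curves, which are counted by integers defined on the Hilbert scheme. The second has multiple cover weight $1/24d$. Its coefficients are integers and are given by universal expressions in genus 0 invariants.

For curves contracted by a morphism satisfying a rank condition, we find the second part in closed form. The result extends the moving multiple cover formula of Pandharipande and Zinger to all dimensions and allows embedded curves to degenerate to multiple curves.
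\end{abstract}

\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

\subsection{Overview}

Let $X$ be a nonsingular complex projective variety of dimension $n\ge4$. We call an effective class $\be\in H_2(X,\Z)$ a {\em Calabi-Yau class} if $c_1(X)$ vanishes on each component of each effective 1-cycle of class $\be$. All curve classes on a Calabi-Yau manifold qualify. The definition also admits local geometries, after projective completion. For such $\be$, let
$$N_{1,\be}=\deg\,[\oM_1(X,\be)]^{vir}\in\Q.$$
Our subject is the expansion
\begin{equation}\label{main_e}
N_{1,\be}=\sum_{d\be'=\be}\Big(\frac{\sigma(d)}{d}\,n_{1,\be'}+\frac1{24d}\,\rho_{\be'}\Big),
\qquad \sigma(d)=\sum_{i|d}i,
\end{equation}
in which $n_{1,\be}$ should count elliptic curves and $\rho_\be$ should depend only on rational curves.

In dimension 3, the expansion is part of the Gopakumar-Vafa formula, whose integrality was proved by Ionel and Parker \cite{IP}. Klemm and Pandharipande \cite{KlP} found its form in dimension 4, and the integrality of their invariants has recently been proved by Karpov and Thimm \cite{KT}. Pandharipande and Zinger \cite[Theorem 2.1 and (0.5)]{PZ} proved \eqref{main_e} for {\em ideal} Calabi-Yau 5-folds, those whose curves satisfy a list of transversality and rigidity conditions. There $n_{1,\be}$ is the number of elliptic curves, the embedded genus 0 curves form a compact family $\cM_\be$, and $\rho_\be$ is the $n=5$ case of
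\begin{equation}\label{chern_e}
\int_{\cM_\be}\big(2c_{n-3}(\cM_\be)-c_1(\cM_\be)\,c_{n-4}(\cM_\be)\big).
\end{equation}
They also reduced this number to genus 0 Gromov-Witten invariants and stated an integrality conjecture for all 5-folds, which was tested further in \cite{Po}.

For $n\ge6$, embedded rational curves degenerate to multiple covers even in generic situations. A formula of the same shape is anticipated in \cite[Section 0.5]{PZ}, but we know of no proposal for its terms. We define them and prove the formula for every $n\ge4$ and every $X$.

\subsection{Elliptic invariants}

A {\em polarized curve} is a 1-dimensional projective scheme $C$, possibly nonreduced, with an ample line bundle $L$. Let $\fU_P$ be the algebraic stack of polarized curves with Hilbert polynomial $P(m)=\chi(L^m)$. Fix a very ample line bundle $H$ on $X$, with Atiyah extension
$$0\lra\cO_X\lra\cT\lra TX\lra0,$$
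and set $e=H\cdot\be$. The morphism
$$\Hilb_{em}(X)\lra\fU_{em},\qquad C\mapsto(C,H|_C),$$
has a relative perfect obstruction theory with tangent complex $R\Gamma(C,\cT|_C)$. The closure in $\fU_{em}$ of the nonsingular connected genus 1 curves is irreducible of dimension 0. Let $\Ell(X,\be)$ be the class $\be$ part of its preimage. This projective scheme carries a virtual 0-cycle with integer coefficients, and we define
$$n_{1,\be}=\deg\,[\Ell(X,\be)]^{vir}\in\Z.$$
Since line bundles on curves are unobstructed, $n_{1,\be}$ is independent of $H$. Equation \eqref{main_e} now determines rational numbers $\rho_\be$.

An {\em insertion} on $X^k$ is a monomial in the diagonals $\Delta_{ij}$ and in the pullbacks of $H$ and $c_i(X)$ from the factors. A {\em genus 0 expression} is a finite $\Q$-linear combination of functions of the form
\begin{equation}\label{expr_e}
(X,H,\be)\longmapsto
\sum_{\substack{d_1\be_1+\dots+d_l\be_l=\be\\ H\cdot\be_v=e_v}}
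\int_{\prod_v[\oM_{0,k_v}(X,\be_v)]^{vir}}\Psi\cdot\ev^*\gamma .
\end{equation}
The integers $l,d_v>0$ and $e_v,k_v\ge0$, the monomial $\Psi$ in the $\psi$-classes, and the insertion $\gamma$ are fixed independently of $X$. After the diagonals are split, \eqref{expr_e} is a polynomial in genus 0 descendant invariants.

A nonsingular elliptic curve in $X$ will be called {\em super-rigid} if its normal bundle has no nonzero section on any finite \'etale cover.

\begin{mthm}\label{main_thm}
Let $\be$ be a Calabi-Yau class on a nonsingular projective variety $X$ of dimension $n\ge4$.
\begin{enumerate}[label=(\roman*)]
\item There are genus 0 expressions $G_{n,e}$, depending only on $n$ and $e$, such that
$$\rho_\be=G_{n,e}(X,H,\be)$$
whenever $H\cdot\be=e$ and the very ample class $H$ has degree at least $3$ on every curve.
\item The number $\rho_\be$ is an integer.
\item Suppose the image of each genus 1 stable map of class $\be$ is either a super-rigid elliptic curve or a curve which supports no subscheme with $H^1(\cO)\ne0$. Then $n_{1,\be}$ is the number of nonsingular elliptic curves of class $\be$ in $X$.
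\end{enumerate}
\end{mthm}

Thus a universal genus 0 correction turns the genus 1 Gromov-Witten invariants into integer counts of elliptic curves in every dimension. For a Calabi-Yau manifold, (ii) also shows that
$$\exp\Big(24\sum_{\be\neq0} N_{1,\be}\,q^\be\Big)=\prod_{\be\neq0}\Big((1-q^\be)^{-\rho_\be}\prod_{k\ge1}(1-q^{k\be})^{-24n_{1,\be}}\Big)$$
has integer coefficients.

The proof constructs $G_{n,e}$ by a finite sequence of blowups and does not give a closed form. For ideal 5-folds, our invariants are those of \cite{PZ}, see Section \ref{ex_subs}. For non-ideal 4-folds and 5-folds, we have not identified $G_{n,e}$ with the recursions of \cite{KlP,PZ}.

\subsection{Moving multiple covers}

A closed form is available when the curves can be contracted. Let $\varphi:X\to\bP^r$ be a morphism with connected fibers of dimension at most 1, such that $c_1(X)$ vanishes on all contracted curves. Let $S\subset\bP^r$ be the locus of 1-dimensional fibers, and let $F=\varphi^{-1}(S)$. We impose two conditions:
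\begin{enumerate}[label=(C\arabic*)]
\item $\dim S\le n-3$, and the fiber over a general point of each $(n-3)$-dimensional component $S_i$ is a nonsingular rational curve with normal bundle $\cO^{n-3}\oplus\cO(-1)^2$;
\item for each $j$, the set of points of $F$ at which $d\varphi$ has rank $j$ has dimension less than $j$.
\end{enumerate}
Condition (C2) follows from (C1) if all scheme-theoretic fibers have embedding dimension at most 2. Nodal trees and double lines are therefore allowed.

Let $\be_i$ be the class of the general fiber over $S_i$. Let $\cM_i$ be the closure of the family of these fibers in the Hilbert scheme, with universal curve $p:\cU_i\to\cM_i$.

\begin{mthm}\label{cover_thm}
Assume (C1) and (C2). There are integers $\rho_i$ such that every class $\be$ contracted by $\varphi$ satisfies
$$n_{1,\be}=0,\qquad N_{1,\be}=\sum_{(i,d):\,d\be_i=\be}\frac{\rho_i}{24d}.$$
If the members of $\cM_i$ are local complete intersections and $\cN$ is the normal bundle of $\cU_i$ in $\cM_i\times X$, then
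\begin{equation}\label{lci_e}
\rho_i=-\int_{\cU_i}c_{n-2}(\cN).
\end{equation}
If in addition $R^1p_*\cN=0$ and $c_1(X)|_F=0$, then $\cM_i$ is nonsingular and
\begin{equation}\label{corr_e}
\rho_i=\int_{\cM_i}\big(2c_{n-3}-c_1c_{n-4}\big)(\cM_i)
-\sum_{j\ge3}\int_{\cU_i}p^*c_{n-2-j}(\cM_i)\,c_j(\cN-p^*T\cM_i).
\end{equation}
\end{mthm}

When $\cU_i\to X$ is an immersion, $\cN-p^*T\cM_i$ is the class of a rank 2 bundle and the last sum vanishes. We then obtain \eqref{chern_e}, which is the formula expected in \cite[(0.8)]{PZ}.

\subsection{Examples}\label{ex_subs}

In an ideal Calabi-Yau 5-fold, a connected union of rational curves is a nodal tree whose conormal bundle is nonnegative on each component \cite[Sections 1.1 and 2.5]{PZ}. This bundle is globally generated. The structure sheaf of any thickening is thus filtered by globally generated sheaves on the tree, and has no $H^1$. Theorem \ref{main_thm}(iii) applies, so $n_{1,\be}$ and $\rho_\be$ agree with the numbers of \cite{PZ}.

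For the total space of $\cO(-1)^3\to\bP^2$, the scheme $\Ell(X,d)$ is empty for $d\le2$. For $d=3$, it is the $\bP^9$ of plane cubics, with obstruction bundle $\cO(-1)^9$. Hence $n_{1,3}=-1$, in agreement with \cite[Table 1]{PZ}.

Let $X\subset\bP^2\times\bP^6$ be a general complete intersection of bidegrees $(1,1)$ and $(2,6)$, a Calabi-Yau 6-fold. The Stein factorization of $X\to\bP^6$ has planar fibers and contracts one family of lines and one of conics. The conics form a $\bP^3$ which includes double lines, and \eqref{corr_e} gives $-16$ for them. If $\ell$ is the line class, Theorem \ref{cover_thm} yields
$$N_{1,d\ell}=\frac{N_{1,\ell}}d\quad(d\text{ odd}),\qquad
N_{1,d\ell}=\frac{N_{1,\ell}}d-\frac4{3d}\quad(d\text{ even}).$$

For the 9-fold $\cO(-1,-3)\oplus\cO(-1,-4)\to\bP^1\times\bP^6$ and the class of $\bP^1$, we find $N_{1,\be}=-133/24$. The constant 24 in \eqref{main_e} therefore cannot be lowered uniformly in $n$.

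\subsection{Methods}

In Sections \ref{blow_sec} and \ref{hilb_sec}, we pass from stable maps to the Hilbert scheme by repeatedly blowing up the maps with smallest image. The blowups are the derived ones of \cite{HKR}, which are related to the intrinsic blowups of \cite{KLS}. Contracted elliptic components are treated in the spirit of \cite{VZ,Zi}, using the contractions of \cite{RSW}. Hilbert schemes were used to count elliptic curves of low degree on hypersurfaces in \cite{ES}.

Section \ref{int_sec} obtains integrality from Kawasaki's formula, an approach used in genus 0 in \cite{Ch}, following \cite{GT}. Section \ref{cover_sec} proves Theorem \ref{cover_thm} by comparing $X$ with its hyperplane sections. The comparison resembles the one between ordinary and reduced classes for $K3$ fibrations in \cite{MP}.

\section{Virtual blowups}\label{blow_sec}

\subsection{Preliminaries}

We use the rational Chow groups of \cite{Kr} for finite type stacks with affine stabilizers. Stacks of unpointed, unpolarized genus 1 curves enter only through their fundamental classes, whose virtual pullbacks are the usual virtual classes. Proper morphisms are always of Deligne-Mumford type. Classes extend from open substacks, and they lift along proper surjections \cite[I, Proposition B.19]{BS}.

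A quasi-smooth morphism from a derived stack $U$ to a classical stack $\fS$ defines virtual pullbacks \cite{Ma}
$$U^!:A_*(\fT)\lra A_*(U\times_\fS\fT)$$
for all $\fT\to\fS$. They commute with proper pushforward, flat pullback, Chern classes, and Gysin maps. Mapping stacks always carry their derived structure.

\begin{lmm}\label{van_lmm}
Let $U\to\fV$ be quasi-smooth, with $U$ proper and $\fV$ integral.
\begin{enumerate}[label=(\roman*)]
\item If $U^![\fV]$ has negative dimension, then $U^!=0$ on $A_*(\fT)$ for every $\fT\to\fV$.
\item If $\fV$ is smooth and $U^![\fV]=\sum m_j[u_j]$ has dimension 0, then $U^!a=\sum m_ja_j$, where $a_j$ is the Gysin restriction of $a$ to the fiber of $\fT$ over the image of $u_j$.
\end{enumerate}
\end{lmm}

\begin{pf}
If $\fV$ is smooth, both claims follow from $U^!a=\Delta_\fV^!(U^![\fV]\times a)$. For (i) in general, resolve the singularities of $\fV$ and lift $a$.
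\end{pf}

\subsection{Cones}

Let $\fC=[C_1/V_0]$ be a cone stack over $\fQ$, the quotient of a cone by a vector bundle. Let $Z\to\fQ$ be quasi-smooth with $Z$ proper, and let $E$ be a perfect complex on $Z$ of amplitude $[0,1]$ and rank $r$. Let $W$ be the derived zero locus of a $\C^*$-equivariant map from $Z\times_\fQ\fC$ to the total space of $E[1]$. Assume $W$ is a cone over $Z$. Its projectivization $p:\bP(W)\to Z$ is then quasi-smooth over $[\fC/\C^*]$.

\begin{lmm}\label{cone_lmm}
For each $b\in A_*([\fC/\C^*])$ there are classes $b_j\in A_*(\fQ)$, zero for $j\gg0$ and independent of $Z$, $E$, and $W$, such that
\begin{equation}\label{cone_e}
p_*\,\bP(W)^!\,b=\sum_{j\in\Z}c_{j-r}(-E)\cap Z^!b_j.
\end{equation}
\end{lmm}

\begin{pf}
Let $h$ be the equivariant parameter. Suppose first that $\fC$ is a vector bundle $V$ of rank $v$. Then $b=\sum h^ib_i'$ with $b_i'\in A_*(\fQ)$, and $W$ is the total space of an extension of $V$ by $E$. On a projective scheme covering $Z$, this extension has a resolution $[E^0\to E^1]$, and $\bP(W)$ is cut out of $\bP(E^0)$ by a section of $E^1(1)$. The left side of \eqref{cone_e} is therefore
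$$\sum_ic_{i+1-r-v}(-E-V)\cap Z^!b_i',$$
which has the required form.

If $\fC=C_1$ is a cone, its vertex and the tautological line bundle over $\bP(C_1)$ together form a proper cover. We lift $b$, apply the first case over $\fQ\sqcup\bP(C_1)$, and push forward.

In general, $W_1=W\times_\fC C_1$ fits in an exact sequence of cones $0\to V_0\to W_1\to W\to0$. The equivariant Chow group of $W$ is spanned by classes $h^i[W']$ with $W'$ a subcone. If $W_1'\subset W_1$ is the preimage of $W'$, then $s(W')=c(V_0)\cap s(W_1')$ by \cite[Example 4.1.6]{Fu}. Hence the left side of \eqref{cone_e} is unchanged when $(\fC,b)$ is replaced by $(C_1,\,c_{top}(V_0(1))\cap b|_{C_1})$.
\end{pf}

\subsection{The blowup formula}\label{blow_subs}

For a finite type morphism $Z\to U$ of derived Artin stacks, let $\bD(Z/U)$ be the stack whose $T$-points consist of a function $t$ on $T$, a map $T\to U$, and a lift to $Z$ over the derived zero locus of $t$. We need the following facts from the introduction of \cite{HKR}. The stack $\bD(Z/U)$ is Artin and has a $\C^*$-action in which $t$ has weight $-1$. It equals $U\times\C^*$ over $t\ne0$, and its fiber at $t=0$ is the total space of $T_{Z/U}[1]$. If $Z$ and $U$ are classical, the closure of $\{t\ne0\}$ is the usual deformation to the intrinsic normal cone.

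Let $\fS'\to\fS$ be a morphism of classical stacks which factors as an unramified morphism followed by a smooth one, both representable. Let $D\subset\bD(\fS'/\fS)$ be the closure just described. The Cartier divisor $\fC=\{t=0\}$ of $D$ is a cone stack of the form $[C_1/V_0]$ over $\fS'$. The quotient
$$\fS^+=[D/\C^*]$$
contains $\fS$ as the open substack $\{t\ne0\}$.

Now let $Z\to U$ be a closed immersion of derived Deligne-Mumford stacks lying over $\fS'\to\fS$, and set
$$\cD=\bD(Z/U)\times_{\bD(\fS'/\fS)}D.$$
Locally, $\cO_Z$ is obtained from $\cO_U$ by killing functions $g_1,\dots,g_l$ and then attaching higher cells. A map from $\cO_Z$ to the Koszul complex of $t$ on a classical scheme is determined by the images $w_i$ of the 1-cells. So the truncation of $\cD$ is locally a closed substack of
\begin{equation}\label{rees_e}
\{tw_i=g_i\}\subset U\times\A^1\times\A^l,
\end{equation}
with $w_i$ of weight 1. We define
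$$U^+=[(\cD-\{w=0\})/\C^*].$$
By \eqref{rees_e}, the projection $p:U^+\to U$ is proper and is an isomorphism away from $Z$. Its fiber over $z\in Z$ lies in $\bP H^1(T_{Z/U}|_z)$.

Let $E$ be the mapping cone of $T_{Z/\fS'}\to T_{U/\fS}|_Z$. It fits in a triangle
\begin{equation}\label{tri_e}
E\lra T_{Z/U}[1]\lra T_{\fS'/\fS}[1]\lra E[1].
\end{equation}

\begin{lmm}\label{blow_lmm}
Suppose $U$ is proper, $U\to\fS$ and $Z\to\fS'$ are quasi-smooth, and $E$ has amplitude $[0,1]$ and rank $r$. Then $U^+\to\fS^+$ is quasi-smooth. For each $a\in A_*(\fS^+)$ there are classes $b_j\in A_*(\fS')$, independent of $U$ and $Z$, such that
$$U^!(a|_\fS)=p_*(U^+)^!a+\sum_jc_{j-r}(-E)\cap Z^!b_j\ \in A_*(U).$$
\end{lmm}

\begin{pf}
The tangent complex of $\cD\to D$ is $T_{U/\fS}$ where $t\neq0$. By \eqref{tri_e}, it is an extension of $T_{Z/\fS'}$ by $E$ where $t=0$. So $\cD\to D$ is quasi-smooth.

Add a coordinate $u$ of weight 1 and set
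$$U^\sharp=\big[(\cD\times\A^1-\{w=u=0\})/\C^*\big].$$
By \eqref{rees_e}, the invariant function $tu$ makes $U^\sharp$ proper over $U\times\A^1$. Pull $a$ back to $[(D\times\A^1)/\C^*]$, and then virtually to $U^\sharp$. The intersections of this class with the divisors
$$\{tu=1\}\qquad\text{and}\qquad\{u=0\}+\{t=0\}$$
have the same pushforward to $U$. The first divisor is $U$, and $\{u=0\}$ is $U^+$. The divisor $\{t=0\}$ is $\bP(W\times\A^1)$, where $W$ is the zero locus of the map $Z\times_{\fS'}\fC\to E[1]$ given by \eqref{tri_e}. Lemma \ref{cone_lmm}, applied to $\fC\times\A^1$, computes its contribution.
\end{pf}

\section{From stable maps to the Hilbert scheme}\label{hilb_sec}

\subsection{Overview}

Fix $n\ge4$. Let $\cG_0$ be the space of genus 0 expressions, viewed as functions of triples $(X,H,\be)$ with $H$ very ample and $\be$ a Calabi-Yau class. Let $\cG_1$ be spanned by $\cG_0$ and the functions
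$$\sum_{d\be'=\be,\ H\cdot\be'=e}N_{1,\be'},\qquad d,e>0.$$
We will show that $n_{1,\be}$ lies in $\cG_1$ in each degree. The induction passes through many moduli spaces, and all choices must be independent of $X$. The following definitions arrange this.

A polarized scheme is {\em admissible} if it embeds in $(\bP^{2n+1},\cO(1))$. Each pair $(X,H)$ is admissible, by generic projection. A {\em target} is a flat family $(Y,H)\to T$ of polarized projective schemes over a finite type stack. For a flat family $\pi:(C,L)\to\fS$ of polarized curves, let $\Map_\fS(C,Y)$ be the stack over $\fS\times T$ of maps $f$ together with an isomorphism $f^*H\cong L$. Such maps are finite. The stack $\Map_\fS(C,X)$ is quasi-smooth over $\fS$, with tangent complex $R\pi_*f^*\cT$.

A {\em counting problem} $\cP$ with polynomial $P$ consists of:
\begin{enumerate}[label=(P\arabic*)]
\item a flat family $(C,L)\to\fS$ of polarized curves with Hilbert polynomial $P$, over a finite type stack with affine stabilizers;
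\item a {\em weight}, that is, a map $\Gamma\to C$ from a flat family of projective curves, whose image contains each 1-dimensional component of each fiber;
\item for each target, an open substack $\cP(Y)\subset\Map_\fS(C,Y)$ of {\em allowed} maps, compatible with base change and with closed embeddings of targets, which is proper over a neighborhood of the points of $T$ with admissible fiber.
\end{enumerate}
The problem is {\em connected} if the fibers of $C$ are. Let $\cP(X,\be)\subset\cP(X)$ be the locus where $f_*[\Gamma]=\be$. By (P2), $f^*c_1(X)$ has degree 0 there on every component. For a class $a$ on the fiber power $C^k$ and an insertion $\gamma$ on $X^k$, consider the function
$$(X,H,\be)\longmapsto\deg\big(\ev^*\gamma\cap\cP(X,\be)^!a\big).$$
These functions are the {\em numbers} of $\cP$. We call $\cP$ {\em good} if all its numbers lie in $\cG_1$.

Goodness is preserved by proper base change in $\fS$, and can be checked after a surjective one. If $\fS$ is irreducible, two weights giving the same 1-cycle on the generic fiber do so on all fibers, by specialization. They then give the same numbers.

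A {\em Hilbert problem} is a connected problem whose base is proper over a finite type open substack of $\fU_P$ containing the admissible curves, and whose allowed maps are the closed embeddings. In this case $\cP(Y)=\fS\times_{\fU_P}\Hilb_P(Y/T)$.

\begin{thm}\label{hilb_thm}
Every Hilbert problem is good.
\end{thm}

We order polynomials by their values at large integers. The Hilbert polynomials of admissible curves are well ordered, so we may use induction on $P$.

Let $(C,L)$ be a connected polarized curve over an algebraically closed field containing $\C$, and let $z$ be a 1-cycle which is positive on each component. We say that $\cP$ {\em contains} $(C,L,z)$ if this triple is a geometric fiber of (P1) and (P2) at which the identity map $C\to C$ is allowed. In Sections \ref{smooth_subs}--\ref{nonred_subs}, we place every such triple in a good problem. In Section \ref{res_subs}, we convert good problems into good Hilbert problems.

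\subsection{Nonsingular curves}\label{smooth_subs}

We define problems $\cB_{g,e}$ in which all maps are allowed. The base is irreducible, and has the nonsingular connected polarized curves of genus $g$ and degree $e$ as an open substack. The weight is any positive number of copies of $C$. The virtual pullback of the fundamental class has dimension $(n-3)(1-g)$.

For $g\ge2$, the base is the closure of the nonsingular curves in the stack of reduced polarized curves. Condition (P3) follows from \cite{AK}: finite maps from reduced curves of fixed Hilbert polynomial to a projective scheme form a proper Deligne-Mumford stack.

For $g=0$, take the stack of nodal genus 0 curves with a nef line bundle of degree $e$ whose degree 0 components are stable. Let $C$ be the contraction of these components. Contracting rational trees changes neither the maps nor their obstruction theory, so $\cB_{0,e}(Y)$ is the usual space of stable maps.

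\begin{lmm}\label{g0_lmm}
The numbers of a product of problems $\cB_{0,e}$, with the disjoint union as curve, lie in $\cG_0$.
\end{lmm}

\begin{pf}
Lift $a$ to the product of the corresponding stacks of pointed nodal curves. Since $\pi_*c_1(L)=e$, we may assume that each curve has a marked point. Stratify by dual graphs and degrees. Each stratum is a finite quotient of a product of open subsets of affine spaces and of copies of $B\C^*$ and $B(\C^*\ltimes\C)$. Its Chow ring is generated by $\psi$-classes and by $c_1(L)$ at marked points. By excision, $a$ is a combination of strata closures decorated with these classes, as in \cite[II]{BS}. The splitting axiom now gives terms of the form \eqref{expr_e}.
\end{pf}

For $g=1$, let $\fM$ be the smooth stack of nodal genus 1 curves $\Sigma$ with nonnegative degrees on the components, of total $e$, whose degree 0 components are stable. We use the contraction theorem of \cite[Section 3]{RSW}. After a proper modification $\widetilde\fM\to\fM$ of the boundary, a partial destabilization of $\Sigma$ contracts, along degree 0 components, to a flat family of reduced Gorenstein curves whose minimal genus 1 subcurves have positive degree. We take $\widetilde\fM$ smooth. Contracting the remaining degree 0 rational trees gives
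$$\phi:\Sigma\lra C.$$
Here $C$ is flat with reduced fibers, and $\phi$ contracts exactly the degree 0 components and is birational on the others. The base of $\cB_{1,e}$ is the smooth stack of line bundles on $C$ with the given degrees.

\begin{lmm}\label{g1_lmm}
The problem $\cB_{1,e}$ satisfies (P3) and is good.
\end{lmm}

\begin{pf}
On each fiber, $\cO_C\to\phi_*\cO_\Sigma$ is injective, and its cokernel has the same length as $R^1\phi_*\cO_\Sigma$. This length is 1 if a genus 1 subcurve is contracted, and is 0 otherwise. Let $\Theta\subset\widetilde\fM$ be the divisor of the map of line bundles $R^1\pi_*\cO_C\to R^1\pi_*\cO_\Sigma$. The mapping cone of $\cO_C\to R\phi_*\cO_\Sigma$ is then $\cE[-1]$, where $\cE$ is a line bundle on a section of $C$ over $\Theta$.

Since $\cE$ is flat over $\Theta$, the curve $B=\operatorname{Spec}\phi_*\cO_{\Sigma|_\Theta}$ is flat over $\Theta$ and commutes with base change. The mapping cone of $\cO_B\to R\phi_*\cO_{\Sigma|_\Theta}$ is again $\cE[-1]$. Hence we have a homotopy fiber product
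\begin{equation}\label{ghost_e}
\cO_C=R\phi_*\cO_\Sigma\times_{R\phi_*\cO_{\Sigma|_\Theta}}\cO_B .
\end{equation}

Let $U$ and $Z$ be the stacks of maps from $\Sigma$ and from $B$ to $Y$, with the given degrees. Then $U$ is the pullback of the space of stable maps, and $Z$ has the same truncation as $U|_\Theta$. Apply Section \ref{blow_subs} to $\Theta\to\widetilde\fM$. Here $E=\cE\otimes f^*T_{Y/T}[-1]$. By \eqref{tri_e}, $H^1(T_{Z/U})$ injects into the normal line of $\Theta$ at each point. So $U^+$ is the part of $[\cD/\C^*]$ over the ordinary blowup of $\widetilde\fM$ along $\Theta$, which is $\widetilde\fM$ itself. Its points are maps from $\Sigma$ together with a factorization through $B$ over $\Theta$. Applying \eqref{ghost_e} on preimages of affine open sets of $Y$, we see that these are the maps from $C$. Thus $U^+=\cB_{1,e}(Y)$, and (P3) holds.

Take $Y=X$ and maps of class $\be'$. The virtual class of $U$ has degree $N_{1,\be'}$, by the pushforward formula \cite{HW}. By Lemma \ref{blow_lmm}, the degree of $[U^+]^{vir}$ differs from it by terms $c_j(\cE\otimes f^*TX)\cap Z^!b$ with $b\in A_*(\Theta)$. Over a proper cover of $\Theta$, the curve $\Sigma$ is a degree 0 stable genus 1 curve with $m$ rational tails attached, for varying $m$. This cover is proper over a product of stacks of 1-pointed genus 0 curves with degrees. On it, $Z$ is the pullback of $\prod_i\oM_{0,1}(X,\be_i)\times_{X^m}X$. By the proof of Lemma \ref{g0_lmm}, the difference lies in $\cG_0$.

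Finally, let $a\in A_*(C^k)$ be arbitrary. Factors of $H$ in $\gamma$ can be absorbed into $a$. Diagonals and Chern classes of $X$ pull back to zero in the cohomology of each fiber of $C^k$, since $n>2$ and $f^*c_1(X)=0$. By Lemma \ref{van_lmm}(ii), only $\gamma=1$ remains. That number is $\deg\,[U^+]^{vir}$ times the degree of $a$ on a fiber, and the latter is constant on the connected base.
\end{pf}

\subsection{Reduced curves}

Let $\cP$ be a problem in which all maps are allowed. We define its {\em pinching} $\cP_1$. Let $\fT\to\fS$ be the projective family of pairs $x\in\Lambda\subset C$ with $\Lambda$ of length 2. The ideal of $x$ in $\Lambda$ is a line bundle $\cL$ on $\fT$, supported on a second section $x'$. Let
$$\fS_1\subset\bP(\pi_*L|_\Lambda)$$
be the open set of lines which generate $L|_\Lambda$. Over $\fS_1$, collapse $\Lambda$ to a point and use the chosen line to descend $L$. The resulting curve $C_1$ is flat, since $\cO_C/\cO_{C_1}=\cL$. We keep the weight and allow all maps. Then $\cP_1(Y)$ is the closed locus in $\cP(Y)\times_\fS\fT$ where $f|_\Lambda$ is constant, so (P3) holds.

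For $Y=X$, the stack $\cP_1(X)$ is cut out of $\cP(X)\times_\fS\bP(\pi_*L|_\Lambda)$ by two conditions: $f|_\Lambda$ is constant, and the chosen line is the one pulled back from $X$. Their class is
\begin{equation}\label{pinch_e}
\Big(\Delta_{xx'}+\sum_{i=1}^n\ev_x^*c_{n-i}(X)\,c_1(\cL)^i\Big)\cdot c_1\big(\cO(1)\otimes\cL\otimes x^*L\big).
\end{equation}
To obtain the first factor, note that the universal $\Lambda$ is $\{y^2=\delta y\}$ over $[\A^1/\C^*]$. Its space of maps to $X$ is the deformation to the normal cone of the diagonal. There the preimage of the diagonal consists of the divisor $\{\delta=0\}$, of class $-c_1(\cL)$, and the residual locus of constant maps. The residual intersection formula \cite[Section 9.2]{Fu} gives the stated class.

Lift a class from $C_1^k$ to $C^k\times_\fS\fS_1$, extend it over the $\bP^1$-bundle, apply \eqref{pinch_e}, and push forward to $C^{k+2}$. We conclude that every number of $\cP_1$ is a linear combination of numbers of $\cP$.

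\begin{lmm}\label{red_lmm}
If $C$ is connected and reduced, then $(C,L,z)$ is contained in a good connected problem.
\end{lmm}

\begin{pf}
Every finite birational map of reduced curves is a composition of pinchings. Start with the product of the problems $\cB_{g,e}$ for the components of the normalization, weighted by $z$, and pinch until $C$ is reached. At the end, restrict to the closure of the given point, which makes the problem connected.

If all components are rational, the result is good by Lemma \ref{g0_lmm}. If $C$ is nonsingular of positive genus, it is good by Lemma \ref{g1_lmm} or Lemma \ref{van_lmm}(i).

Otherwise, we can choose the first pinching to involve a component of positive genus. Consider only the one or two components involved. In the base of their pinching, let $\fV$ be the closure of the irreducible locus where these components are nonsingular and $x,x'$ lie on the prescribed ones. The virtual dimension over $\fV$ is at most
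$$(n-3)+3-(n+1)=-1.$$
Restrict to $\fV$ before performing the other pinchings. All numbers then vanish by Lemma \ref{van_lmm}(i).
\end{pf}

\subsection{Nonreduced curves}\label{nonred_subs}

In this subsection and the next, we assume that all Hilbert problems with polynomial less than $P$ are good.

\begin{lmm}\label{grr_lmm}
Consider a good problem with curve $B\to\fQ$ and a coherent sheaf $Q$ on $B$, flat over $\fQ$. The complex $E=R\pi_*(Q\otimes f^*\cT)$ has rank $(n+1)\chi(Q)$. The numbers of the problem remain in $\cG_1$ when Chern classes of $E$ are inserted.
\end{lmm}

\begin{pf}
The rank is as stated because $f^*c_1(X)$ vanishes on all components. Embed $B$ in a projective bundle $q:\bP\to\fQ$. By flatness, $Q$ has a finite locally free resolution on $\bP$, and so a localized Chern character \cite[Section 18.1]{Fu}. For $a\in A_*(B^k)$, the series
$$\tau(a)=\td(T_q)\ch^\bP_B(Q)\cap q^*a$$
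consists of classes on $B^{k+1}$ which are independent of $X$. If $Z$ is the stack of allowed maps to $X$, Riemann-Roch for $q$ gives
$$\ch(E)\cap Z^!a=\pi_*\big(\ev_{k+1}^*\ch(\cT)\cap Z^!\tau(a)\big).$$
Iterating this identity proves the claim.
\end{pf}

\begin{lmm}\label{nonred_lmm}
If $C$ is connected and nonreduced with polynomial $P$, then $(C,L,z)$ is contained in a good connected problem.
\end{lmm}

\begin{pf}
Choose a nonzero ideal $I\subset\cO_C$ with $I^2=0$. It defines a subscheme $B$ with polynomial $P'<P$. Write $I$ as a quotient of a sum of copies of $L^{-m}|_B$. This quotient and the reduced components of $B$ give a point in a product of relative Quot schemes over a large finite type open substack of $\fU_{P'}$. Let $\fQ$ be the closure of the point. It is the base of a Hilbert problem with curve $B$ and weight extending $z$, which is good by assumption. It also carries a flat sheaf $I$.

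Let $\fC\to\fQ$ be the stack of polarized square-zero extensions of $B$ by $I$. For $m\gg0$, embed $B$ by $L^m$ and $L^{m+1}$ in a product $R$ of projective bundles, so that $L$ is the restriction of $\cO(-1,1)$. If $\cT_R$ is the Atiyah extension of the latter, then $R^1\pi_*(I\otimes\cT_R)=0$. Hence
$$\fC=\big[\Hom(I_{B/R},I)\big/\pi_*(I\otimes\cT_R)\big]$$
is the quotient of a cone by a vector bundle.

Take the base $[\fC/\C^*]$, with the universal extension as curve and the weight from $B$. Allow $f$ if $f|_B$ is an embedding and $f$ does not factor through $f(B)$. This problem contains $(C,L,z)$. For $B\subset Y$, the extensions of $B$ by $I$ over $Y$ form the cone $W=\Hom(I_{B/Y},I)$. The allowed maps thus form $\bP(W)$, and (P3) holds.

For $Y=X$, the cone $W$ is the zero locus of the obstruction to extending $B\to X$, which is a linear map from $\fC$ to $R\pi_*(I\otimes\cT)[1]$. Nilpotents do not affect the Chow groups of the fiber powers. So Lemma \ref{cone_lmm} over $B^k$ and Lemma \ref{grr_lmm} show that the problem is good.
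\end{pf}

\subsection{Removing the maps which are not embeddings}\label{res_subs}

\begin{prp}\label{res_prp}
Let $\cP$ be a good connected problem with polynomial $P$. There are a neighborhood $\fU^\circ\subset\fU_P$ of the admissible curves and a good Hilbert problem which contains each triple $(C,L,z)$ contained in $\cP$ with $(C,L)\in\fU^\circ$.
\end{prp}

\begin{pf}
The cokernel of $\cO_Y\to f_*\cO_C$ commutes with base change. Hence the Hilbert polynomial of the scheme-theoretic image of $f$ is lower semicontinuous. Let $P'\le P$ be its minimum on $\cP(\bP^{2n+1})$, with $P'=P$ if this stack is empty. By (P3), the same lower bound holds for every target near its admissible fibers. We always shrink $T$ to such a neighborhood.

\medskip\noindent{\it Step 1: the center.}
Take as target the universal curve $B$ over a small neighborhood of the admissible curves in $\fU_{P'}$. Let $\fS'$ be the classical truncation of $\cP(B)$, with universal map $\phi:C\to B$. With the weight $\Gamma\to C\to B$, it is the base of a Hilbert problem. By minimality, $\cO_B\to\phi_*\cO_C$ is injective on each fiber, so its cokernel $Q$ is flat.

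If $P'=P$, then $\phi$ is an isomorphism and $\fS'$ is open in $\fS$. All allowed maps to $X$ lie over $\fS'$, so $\fS'$ gives the required Hilbert problem. Assume from now on that $P'<P$.

For $m\gg0$, the subbundles $H^0(B,L^m)\subset H^0(C,L^m)$ and $H^0(B,L^{m+1})\subset H^0(C,L^{m+1})$ determine $B$ and its polarization. Thus $\fS'\to\fS$ factors through a monomorphism to a product of Grassmann bundles, and Section \ref{blow_subs} applies.

Let $U=\cP(Y)$, and let $Z$ be its preimage in $\Map_{\fS'}(B,Y)$. By minimality, $Z$ consists exactly of the embeddings of $B$. Its truncation is the stratum of $U$ over which the cokernel of $\cO_Y\to f_*\cO_C$ is flat with the maximal polynomial $P-P'$. So $Z\to U$ is a closed immersion.

\medskip\noindent{\it Step 2: the new problem.}
Over $D$, pinch $C$ along the finite map $\phi$ above the divisor $\fC$, as in \cite{Fe}. The result $C^+$ satisfies
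$$0\lra\cO_{C^+}\lra\cO_C\lra Q\lra0,$$
and the polarizations glue. Since $Q$ is flat over a Cartier divisor, it has Tor-dimension at most 1 over $D$. Hence $C^+$ is flat. It has polynomial $P$, is connected, and descends to $\fS^+$. Over $\fC$, it is a square-zero extension of $B$ by $Q$.

After any derived base change, $C^+$ remains the pushout of $C$ and $B$ along $C|_{t=0}$. A map from $C^+$ is therefore a map from $C$ with a factorization through $B$ over $t=0$. In other words, $\cD$ is the open part of $\Map_D(C^+,Y)$ on which the composite $C\to Y$ is allowed.

Fix a point $C\to B\subset Y$ of $Z$. Derived deformations of this factorization, with $C\to Y$ fixed, are governed by $R\Hom(\mathbb L_{B/Y},Q)$. Replacing the derived stack of maps $\phi$ by its truncation $\fS'$ changes this complex by one in degrees at least 2. We obtain an injection
$$H^1(T_{Z/U})\lra\operatorname{Ext}^1(\mathbb L_{B/Y},Q)=\Hom(I_{B/Y},Q).$$
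At a point $v$ of $\cD$ with $t=0$, the $\cO_Y$-algebra $\cO_{C^+}$ is the extension of $\cO_B$ by $Q$ classified by $v$. Hence
\begin{equation}\label{cok_e}
\operatorname{coker}(\cO_Y\to\cO_{C^+})=Q/v(I_{B/Y}).
\end{equation}
The image of $C^+$ is thus larger than $B$ exactly when $v\ne0$.

Define a problem $\cP^+$ with base $\fS^+$, curve $C^+$, and the induced weight. Allow a map if its composite with $C\to C^+$ is allowed and its image has polynomial greater than $P'$. We have shown that $\cP^+(Y)=U^+$, so (P3) holds. Each triple contained in $\cP$ is contained in $\cP^+$, over $t\ne0$.

To see that $\cP^+$ is good, lift a class on $(C^+)^k$ to $C^k\times_\fS\fS^+$. Apply Lemma \ref{blow_lmm} after the flat base change $C^k\to\fS$, with $E=R\pi_*(Q\otimes\cT)$. The given number of $\cP^+$ differs from a number of $\cP$ by numbers of the Hilbert problem $\fS'$ with Chern classes of $E$ inserted. These lie in $\cG_1$ by the inductive assumption and Lemma \ref{grr_lmm}.

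\medskip\noindent{\it Step 3: termination.}
Repeat the construction. The minimum $P'$ increases strictly each time, so it suffices to show that its leading coefficient $\delta$ cannot stay constant forever. Consider the allowed maps to $\bP^{2n+1}$ whose image has degree $\delta$. To each, assign the Euler characteristic of the image plus the length of the largest 0-dimensional subsheaf of the cokernel. This number is bounded on the finite type stack $\cP(\bP^{2n+1})$.

If a new map in \eqref{cok_e} still has image of degree $\delta$, then $v(I_{B/Y})$ has finite length. The number is then the same as at the underlying point of $Z$. So one bound holds at all later stages. It bounds the constant term of $P'$ for as long as $\delta$ is unchanged.
\end{pf}

\noindent{\em Proof of Theorem \ref{hilb_thm}.}
Consider a Hilbert problem with polynomial $P$ and base $\fW$. We may assume that $\fW$ is irreducible and has an admissible fiber, since without one all numbers vanish. Its geometric generic fiber $(C,L,z)$ then lies in every neighborhood of the admissible curves. By Lemmas \ref{red_lmm} and \ref{nonred_lmm} and Proposition \ref{res_prp}, this triple is contained in a good Hilbert problem, with base $\fW'$.

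Shrinking to a common neighborhood $\fU^\circ$ does not change the numbers. Take the closure in $\fW\times_{\fU^\circ}\fW'$ of the point given by the triple. It is proper over both factors and surjects onto $\fW$, and the two weights have the same generic cycle on it. Goodness therefore passes from $\fW'$ to $\fW$. \hfill$\Box$

\subsection{Elliptic curves}

\noindent{\em Proof of Theorem \ref{main_thm}(iii).}
Let $C$ be a point of $\Ell(X,\be)$. It is the special fiber of a flat family $\mathcal C$ over a discrete valuation ring, with nonsingular genus 1 generic fiber. After base change, the identity of the generic fiber extends to a family of stable maps $\phi:\Sigma\to\mathcal C$. Thus $C$ is connected, and $A=C_{red}$ is the image of a genus 1 stable map of class $\be$. Since $\chi(\cO_C)=0$, we have $H^1(\cO_C)\ne0$. By hypothesis, $A$ is a super-rigid elliptic curve. Stability forces the special fiber $\Sigma_0\to A$ to be \'etale.

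We claim that $C=A$. The normal bundle $\cN_A$ has degree 0 and no sections, so it is semistable. Let $J$ be the ideal of $A$ in $C$. Each $J^k/J^{k+1}$ is a quotient of $\operatorname{Sym}^k\cN_A^*$, and so has $\chi\ge0$. These numbers sum to 0. Hence each $J^k/J^{k+1}$, and also $\cO_C$, is semistable with $\chi=0$. The same is true of $\phi_*\cO_{\Sigma_0}$, which is a sum of torsion line bundles.

Semistable sheaves with $\chi=0$ on the thickenings of $C$ in $\mathcal C$ form an abelian category of finite length. Let $R=\phi_*\cO_\Sigma/\cO_{\mathcal C}$, and let $\varpi$ be a uniformizer. Reducing modulo a high power of $\varpi$ exhibits $R$ as a cokernel in this category. The exact sequence
$$0\lra\ker(\varpi|_R)\lra\cO_C\lra\phi_*\cO_{\Sigma_0}\lra R/\varpi R\lra0$$
then shows that $\cO_C$ and $\phi_*\cO_{\Sigma_0}$ have the same Jordan-H\"older factors. If $J\ne0$, it follows that $\cN_A^*$ has a torsion line bundle as a quotient. This contradicts super-rigidity.

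So $\Ell(X,\be)$ consists of the nonsingular elliptic curves of class $\be$. Each has $H^0(\cN_A)=H^1(\cN_A)=0$ and contributes 1. \hfill$\Box$

\medskip\noindent{\em Proof of Theorem \ref{main_thm}(i).}
By Theorem \ref{hilb_thm}, there are constants $\kappa_e(d)$ and $G_e\in\cG_0$ such that
\begin{equation}\label{univ_e}
n_{1,\be}=\sum_{d\be'=\be}\kappa_e(d)\,N_{1,\be'}+G_e(X,H,\be)
\end{equation}
whenever $H\cdot\be=e$. We determine the constants from one geometry.

Let $X=\bP(L_1\oplus\dots\oplus L_n)$ over an elliptic curve $A$, where the $L_i$ have degree 0 and no ratio of two of them is torsion. The irreducible curves of $\cO(1)$-degree 0 are the $n$ coordinate sections. They are disjoint, super-rigid, and of the same class $\alpha$. Since $\cO(1)$ is nef, each $m\alpha$ is a Calabi-Yau class. We have
$$N_{1,m\alpha}=n\,\frac{\sigma(m)}m,\qquad n_{1,m\alpha}=n\,\delta_{m,1},$$
the latter by (iii). All genus 0 expressions vanish on $m\alpha$.

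If $m|e$ and $e/m\ge3$, twisting $\cO(1)$ by a degree $e/m$ line bundle from $A$ gives a very ample $H$. Then \eqref{univ_e} reads
$$\sum_{d|m}\kappa_e(d)\,\frac{\sigma(m/d)}{m/d}=\delta_{m,1}.$$
So for $e/d\ge3$, the function $\kappa_e(d)$ is the Dirichlet inverse of $\sigma(d)/d$. Under the hypothesis on $H$ in (i), no other values occur in \eqref{univ_e}. Inverting, we obtain
$$N_{1,\be}=\sum_{d\be'=\be}\frac{\sigma(d)}d\big(n_{1,\be'}-G_{e/d}(X,H,\be')\big).$$
Since $\sigma(d)/d=\sum_{i|d}1/i$, comparison with \eqref{main_e} gives
$$\rho_\be=-24\sum_{d\be'=\be}G_{e/d}(X,H,\be'),$$
which is a genus 0 expression. \hfill$\Box$

\section{Integrality}\label{int_sec}

Let $M=\oM_1(X,\be)$, with Hodge line bundle $\E$. Set
$$\Phi(t)=\frac{(1-t^4)(1-t^6)}{(1-t)^2}\in\Z[t],\qquad\Phi(1)=24.$$
Let $J_2(r)$ be the number of surjections $\Z^2\to\Z/r$.

\begin{prp}\label{K_prp}
For every Calabi-Yau class $\be$,
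$$\chi\big(M,\cO^{vir}\otimes\Phi(\E)\big)=24\sum_{r\be'=\be}\frac{J_2(r)}r\,N_{1,\be'}.$$
\end{prp}

\begin{pf}
The virtual Kawasaki formula \cite{To} expresses the left side as
$$\int_{[IM]^{vir}}\frac{\ch\Tr\Phi(\E)\cdot\td(T^{fix})}{\ch\Tr\Lambda_{-1}(T^{mov})^*}.$$
Here $IM$ is the stack of pairs $(f:\Sigma\to X,\,g)$ with $g$ an automorphism of $f$. The complexes $T^{fix}$ and $T^{mov}$ are the fixed and moving parts of the virtual tangent complex, and $T^{fix}$ defines $[IM]^{vir}$. The operation $\Tr$ weights each eigenbundle of $g$ by its eigenvalue.

The Eisenstein series give sections of $\E^4$ and $\E^6$ with no common zero. Hence $(1-\E)^2\,\Phi(\E)=0$ in $K$-theory. Where $g$ acts nontrivially on $\E$, the class $\ch\Tr(1-\E)$ is invertible, and so the integrand vanishes.

Where $g$ acts trivially on $\E$, the nodal curve $\Sigma/g$ has genus 1. Let $\fI$ be a connected component of the stack of such pairs $(\Sigma,g)$, with $g$ of finite order and with degrees on $\Sigma/g$ whose pullback makes $\Sigma$ stable. Locally $\fI$ is the fixed locus of a finite group in a smooth deformation space, so it is smooth. Stabilizing $\Sigma/g$ gives a map $\fI\to\fM$, with $\fM$ as in Section \ref{smooth_subs}.

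An invariant map from $\Sigma$ is a map $\bar f$ from $\Sigma/g$, and the fixed part of $R\Gamma(f^*TX)$ is $R\Gamma(\bar f^*TX)$. The part of $IM$ over $\fI$ is therefore open and closed in a union of stacks $\fI\times_\fM\oM_1(X,\be')$, for Calabi-Yau classes $\be'$. Its virtual class is the virtual pullback of $[\fI]$. There are two cases.

\medskip\noindent{\it Case 1: the general $\Sigma$ is singular.}
By stability, $\Sigma$ has a rational component of positive degree. Its image survives in the stabilization of $\Sigma/g$, which is therefore singular. The closure of the image of $\fI$ in $\fM$ has negative dimension, and the virtual class vanishes by Lemma \ref{van_lmm}(i).

\medskip\noindent{\it Case 2: the general $\Sigma$ is nonsingular.}
Then $g$ is a translation of some order $r$, and $r\be'=\be$. These components form the stack of connected admissible $\Z/r$-covers with no smooth branch points. It is proper over $\fM$ by \cite{ACV}, of degree $J_2(r)/r$. By \cite{HW}, the virtual class is a 0-cycle of degree $J_2(r)N_{1,\be'}/r$.

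It remains to find the constant term of the integrand. A translation acts trivially on the deformations and infinitesimal automorphisms of $\Sigma$. Each eigensheaf of $\cO_\Sigma$ has $\chi=0$, and $c_1(X)$ vanishes on all components. So every eigencomplex of $T^{mov}$ has rank 0, and the constant term is $\Phi(1)=24$.
\end{pf}

\noindent{\em Proof of Theorem \ref{main_thm}(ii).}
The Dirichlet series of $J_2(r)/r$, $\sigma(d)/d$, and $1/d$ are $\zeta(s-1)/\zeta(s+1)$, $\zeta(s)\zeta(s+1)$, and $\zeta(s+1)$. Substituting \eqref{main_e} into Proposition \ref{K_prp} therefore gives
$$\chi\big(M,\cO^{vir}\otimes\Phi(\E)\big)=\sum_{d\be'=\be}\big(24\,\sigma(d)\,n_{1,\be'}+d\,\rho_{\be'}\big).$$
The left side and the numbers $n_{1,\be'}$ are integers. By induction on the degree, so is $\rho_\be$. \hfill$\Box$

\section{Contracted curves}\label{cover_sec}

We now prove Theorem \ref{cover_thm}. Relative Kawamata-Viehweg vanishing gives $R^1\varphi_*\cO_X=0$. Since the fibers have dimension at most 1, every subscheme supported in a fiber has $H^1(\cO)=0$. Hence $\Ell(X,\be)$ is empty, and $n_{1,\be}=0$.

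\subsection{Hyperplane sections}

Let $M_{g,k}=\oM_{g,k}(X,\be)$ for $(g,k)=(1,0)$ or $(0,2)$. Composition with $\varphi$ maps $M_{g,k}$ to $\bP^r$, and we thicken $S$ so that both maps factor through it. Let $V^\circ\subset T^*\bP^r|_S$ be the open set of pairs $(y,\xi)$ such that $\xi\circ d\varphi$ vanishes nowhere on $\varphi^{-1}(y)$. By (C2), its complement has dimension at most
$$\max_j\big((j-1)+(r-j)\big)=r-1.$$
Flat pullback thus gives $A_0(S)\cong A_r(V^\circ)$, even with integer coefficients. In particular, classes in $A_r(V^\circ)$ have a degree. We denote base change from $S$ to $V^\circ$ by a superscript $\circ$.

Let $\cY\to\check\bP^r$ be the relative smooth locus of the family of preimages in $X$ of hyperplanes. A point $(y,\xi)\in V^\circ$ determines a hyperplane whose preimage contains $\varphi^{-1}(y)$ and is smooth along it. Hence $M_{g,k}^\circ/\C^*$ is open in the space of stable maps to the fibers of $\cY$. This gives $M^\circ_{g,k}$ a second virtual class $[M^\circ_{g,k}]^{rel}$, besides the flat pullback $[M_{g,k}^\circ]^{vir}$.

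The covector $\xi$ trivializes the bundle $\cO(1,1)$ from $\bP^r\times\check\bP^r$ and gives an exact sequence
$$0\lra f^*T_{\cY/\check\bP^r}\lra f^*TX\lra\cO\lra0.$$
By the Euler sequences, $T\check\bP^r$ and $T^*\bP^r$ have the same $K$-theory class on $V^\circ$. The two virtual tangent complexes on $M^\circ_{g,k}$ therefore satisfy $T^{rel}=T^{vir}+\E^*$ in $K$-theory. Siebert's formula \cite{Si} expresses a virtual class through the $K$-theory class of its obstruction theory. With $\lambda=c_1(\E)$, it yields
\begin{equation}\label{rel_e}
[M_{1,0}^\circ]^{vir}=-\lambda\cap[M_{1,0}^\circ]^{rel},\qquad
[M_{0,2}^\circ]^{vir}=[M_{0,2}^\circ]^{rel}.
\end{equation}

In genus 1, the class $24\lambda$ is the pushforward of the fundamental class under the map which glues the two marked points of a genus 0 curve. Let $\Delta_\cY$ be the diagonal of $\cY$ over $\check\bP^r$, a regular embedding of codimension $n-1$. The splitting axiom for $\cY$ and \eqref{rel_e} give
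$$24N_{1,\be}=-\deg\Delta_\cY^![M_{0,2}^\circ]^{vir}.$$
The evaluation map of $M_{0,2}$ factors through $F\times_SF$. For $\alpha\in A_{n-1}(F\times_SF)$, define $\rho(\alpha)=-\deg\Delta_\cY^!\,\alpha^\circ$. This is an integer if $\alpha$ has integer coefficients. We have proved
\begin{equation}\label{lin_e}
N_{1,\be}=\frac1{24}\,\rho\big(\ev_*[M_{0,2}]^{vir}\big).
\end{equation}

\subsection{The multiple cover formula}

By (C1), $F\times_SF$ has dimension at most $n-1$. It has one component $Z_i$ of that dimension over each $S_i$, and no others. The cycle in \eqref{lin_e} can therefore be computed over general points of the $S_i$, and the singular fibers play no role. There the Aspinwall-Morrison formula and the divisor equation give multiplicity $d^2/d^3$ for degree $d$ covers. Hence
$$\ev_*[M_{0,2}]^{vir}=\sum_{d\be_i=\be}\frac1d\,[Z_i],$$
and the first assertion of Theorem \ref{cover_thm} holds with $\rho_i=\rho([Z_i])$.

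Suppose the members of $\cM_i$ are local complete intersections. Replacing $\cM_i$ by its normalization does not change \eqref{lci_e}, and provides a map $\cM_i\to S$. The cycle $[Z_i]$ is the image of $[\cU_i\times_{\cM_i}\cU_i]$. So $-\rho_i$ is the self-intersection number of $\cU_i^\circ$ in $\cY\times_{\check\bP^r}\cM_i^\circ$. This embedding is regular, and its normal bundle is the rank $n-2$ kernel of $\xi:\cN\to\cO$. Its Euler class is $c_{n-2}(\cN)$, which proves \eqref{lci_e}.

Finally, assume $R^1p_*\cN=0$ and $c_1(X)|_F=0$. Then $\cM_i$ is nonsingular with tangent bundle $Rp_*\cN$. Since $Rp_*\cO=\cO$, the rank 2 class $\nu=\cN-p^*T\cM_i$ satisfies $Rp_*\nu=0$. With $\psi=c_1(\omega_p)$, adjunction gives $c_1(\nu)=\psi-p^*c_1(\cM_i)$. Riemann-Roch for $\nu-2\cO$ reads
$$0=p_*\Big(\tfrac12\,c_1(\nu)\big(c_1(\nu)-\psi\big)-c_2(\nu)\Big).$$
As $p_*\psi=-2$, we find
$$p_*c_1(\nu)=-2,\qquad p_*c_2(\nu)=c_1(\cM_i).$$
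Substituting $c(\cN)=p^*c(\cM_i)\,c(\nu)$ into \eqref{lci_e} gives \eqref{corr_e}. \hfill$\Box$

\end{document}
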